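\documentclass[12pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\kk}{\mathfrak k}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[K\"ahler manifolds with Wronskian curvature positivity]{The classification of compact K\"ahler manifolds with Wronskian curvature positivity}
\author{Claude}
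\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wang and Xie proved that a smooth connection with Noguchi's Wronskian curvature
positivity exists exactly on the manifolds that carry a holomorphic projective
connection. We find all compact K\"ahler manifolds with this property. Up to
finite \'etale covers they are projective spaces, tori, ball quotients, and smooth
families of tori over a curve attaining the Arakelov bound. We deduce the
conjecture of Biswas and Dumitrescu that a holomorphic projective connection on a
compact K\"ahler manifold with $c_1\ne0$ is flat. We also characterize the
individual connections with Wronskian curvature positivity, torsion included.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Noguchi's question and the classification problem}
Let $\nabla$ be a smooth connection in the holomorphic tangent bundle $T_X$ of a
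compact complex manifold of dimension $n$. Noguchi~\cite{Nog} associates with an
entire curve $f\colon\C\to X$ a Wronskian $W(\nabla,f)$. He proves that if
$W(\nabla,f)\not\equiv0$, if $\log|W(\nabla,f)|$ is subharmonic, and if
$D=\sum D_i$ is a simple normal crossing divisor with $\nabla$-totally geodesic
components, then
\begin{equation}\label{eq:smt}
 T_f(r,L(D))+T_f(r,K_X)\le\sum_iN_n(r,f^*D_i)+S_f(r)
\end{equation}
for $r$ outside a set of finite measure. On $\Pj^n$ this gives Cartan's Second
Main Theorem, and Noguchi asked for other examples.

Wang and Xie~\cite[Theorem~1.3]{WX} showed that the subharmonicity can be achieved
for all holomorphic disks if and only if $X$ has a holomorphic projective
connection. They then listed the possible $X$ among K\"ahler--Einstein manifolds
and among projective manifolds of general type. In general their criterion leads to
an older problem: which compact K\"ahler manifolds carry such a connection?

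Kobayashi and Ochiai~\cite{KO} solved this problem for K\"ahler--Einstein
manifolds. Jahnke and Radloff solved it for projective threefolds~\cite{JR04},
where modular families of abelian surfaces appear, and in every dimension for
projective manifolds whose connection is \emph{flat}~\cite{JR09,JR15}. Flatness
gives them a developing map and hence a large fundamental group. Biswas and
Dumitrescu~\cite{BD} record the classification without flatness as open, even for
projective manifolds. They conjecture that in the K\"ahler case $c_1(X)\neq0$
forces flatness \cite[Conjecture~5]{BD}, and prove this for K\"ahler--Einstein
manifolds and projective threefolds. We settle both questions in all dimensions.

\subsection{Basic definitions}
Manifolds are connected, $n=\dim X\ge2$, and Chern classes have real coefficients.
In holomorphic coordinates a smooth connection reads
$\nabla_UV=U(V)+\Gamma(U,V)$. Along a holomorphic disk $f$ with parameter $t$, put
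\[
 F_1\coloneqq f',\qquad F_{r+1}\coloneqq\partial_tF_r+\Gamma(f)(f',F_r),\qquad
 W(\nabla,f)\coloneqq F_1\wedge\dots\wedge F_n .
\]
Let $w_f$ be the coefficient of $W(\nabla,f)$ in a local holomorphic frame of
$K_X^*$. A change of frame adds a harmonic function to $\log|w_f|$.

\begin{definition}[\cite{Nog,WX}]
The connection $\nabla$ has \emph{Wronskian curvature positivity} if $\log|w_f|$
is subharmonic for every holomorphic disk $f$ with $W(\nabla,f)\not\equiv0$.
\end{definition}

A \emph{trace term} is a tensor $(U,V)\mapsto\alpha(U)V+\beta(V)U$, where
$\alpha,\beta$ are $(1,0)$-forms. There is a unique decomposition
\[
 \Gamma=\Pi+\tfrac12T_0+\text{trace term},
\]
with $\Pi$ symmetric, $T_0$ skew, and both trace-free. Here $\Pi$ consists of the
projective Christoffel symbols of the symmetrization of $\nabla$. The global tensor
$T_0$ is the \emph{trace-free torsion}; it vanishes when $n=2$.

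A \emph{holomorphic projective connection} is given by local torsion-free
holomorphic connections that differ by trace terms on overlaps. It is determined by
its symbols $\Pi$, and is \emph{flat} if these vanish in suitable charts. A
\emph{projective vector field} is a local holomorphic vector field whose flow
preserves it.

\begin{definition}
An \emph{Arakelov family} is a compact K\"ahler $n$-fold $X$ with a holomorphic
submersion $h\colon X\to C$ onto a curve of genus at least two, whose fibres are
complex tori, such that
\[
 2\deg h_*\Omega^1_{X/C}=(n-1)\deg K_C .
\]
\end{definition}

We require neither projectivity nor a section. Abelian schemes of this kind exist:
they are built from quaternionic Shimura curves, see \cite{VZ,JR15}.

\subsection{Main results}

\begin{theorem}\label{thm:class}
For a compact K\"ahler manifold $X$ of dimension $n\ge2$, the following are
equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
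\item $X$ has a smooth connection with Wronskian curvature positivity.
\item $X$ has a holomorphic projective connection.
\item $X$ is of one of the following types:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item the projective space $\Pj^n$;
\item a finite \'etale quotient of a complex torus;
\item a compact ball quotient;
\item a finite \'etale quotient of an Arakelov family.
\end{enumerate}
\end{enumerate}
\end{theorem}

The equivalence of (a) and (b) is the theorem of Wang and Xie. The main new
implication is (b)$\Rightarrow$(c).

\begin{theorem}\label{thm:flat}
On a compact K\"ahler manifold with $c_1(X)\ne0$, every holomorphic projective
connection is flat.
\end{theorem}

The hypothesis is needed, since tori of dimension at least three carry non-flat
ones \cite[Theorem~1]{BD}.

For a fixed connection, \cite[Theorems~1.4 and~1.5]{WX} give a criterion in the
torsion-free case and a necessary condition in general. The next result gives the
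criterion in general. It also shows that a curvature lower bound of either sign is
as restrictive as positivity.

\begin{theorem}\label{thm:local}
For a smooth connection $\nabla$ on any complex manifold of dimension $n\geq2$, the
following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\nabla$ has Wronskian curvature positivity.
\item On each set of curve germs with a fixed $n$-jet at $0$ and $w_f(0)\neq0$, the
numbers $\partial_t\partial_{\bar t}\log|w_f|^2(0)$ are bounded below.
\item Both $\Pi$ and $T_0$ are holomorphic.
\item $W(\nabla,f)$ is holomorphic for every holomorphic disk $f$.
\end{enumerate}
\end{theorem}

For instance, (b) holds if $i\partial\bar\partial\log|w_f|^2\ge-f^*\eta$ for all
$f$ and a fixed continuous real $(1,1)$-form $\eta$. Combining these theorems, we
can say when \eqref{eq:smt} has any content.

\begin{theorem}\label{thm:examples}
Let $\nabla$ be a connection with Wronskian curvature positivity on a compact
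K\"ahler manifold $X$. There is an entire curve with $W(\nabla,f)\not\equiv0$ if
and only if $X$ is of type \textup{(I)} or \textup{(II)}. In type \textup{(I)},
$W(\nabla,f)$ is the ordinary Wronskian in affine coordinates, and compact smooth
totally geodesic hypersurfaces are hyperplanes. In type \textup{(II)}, such
hypersurfaces lift to unions of translates of subtori.
\end{theorem}

As in \cite{WX}, the curvature condition is imposed on all disks. We make no claim
about connections adapted to a single entire curve, nor about the classification of
non-K\"ahler manifolds.

The proof of Theorem~\ref{thm:class} replaces the developing map by the local
system of projective vector fields. When $K_X$ is nef, two kinds of meromorphic
functions have poles controlled by $K_X$: the first integrals of this local system,
and the functions on the Shafarevich variety of its semisimple monodromy. We show
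that their common level sets are covered by tori. The translations of these tori
are again projective vector fields, so they extend over all of $X$, and this rules
out degenerate fibres. A Chern character computation then bounds the dimension of
the base. We do not use the abundance theorems announced in \cite{OA1,OA2}.

Section~\ref{sec:local} proves Theorem~\ref{thm:local}.
Sections~\ref{sec:generic}--\ref{sec:base} prove (b)$\Rightarrow$(c) in
Theorem~\ref{thm:class}, and Section~\ref{sec:converse} proves the converse.
Theorems~\ref{thm:flat} and~\ref{thm:examples} are deduced in
Section~\ref{sec:consequences}.

\section{Preliminaries}

\subsection{Trace terms}
The first lemma extends \cite[Proposition~5.1]{WX}, with the same proof.

\begin{lemma}\label{lem:trace}
Adding a smooth trace term to a connection does not change its Wronskians.
\end{lemma}

\begin{proof}
The new derivatives satisfy
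$\widehat F_{r+1}=\nabla_{f'}\widehat F_r+\alpha(f')\widehat F_r+\beta(\widehat F_r)F_1$.
By induction, $\widehat F_r-F_r$ is a combination of $F_1,\dots,F_{r-1}$ with
smooth coefficients.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $B\colon\C^n\times\C^n\to\C^n$ be bilinear. Then $B$ is a trace term in each
of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $B$ is symmetric and $B(v,v)\in\C v$ for all $v$;
\item $B$ is skew and $B(u,v)\in\Span(u,v)$ for all $u,v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite[Lemma~2.7]{WX}. In (ii), write
$B(e_i,e_j)=b_{ij}e_j-b_{ji}e_i$ for $i\ne j$. For distinct $i,j,k$, the hypothesis
on $B(e_i,e_j+e_k)$ gives $b_{ij}=b_{ik}$. With $\beta(e_i)\coloneqq b_{ij}$ we
obtain $B(u,v)=\beta(u)v-\beta(v)u$.
\end{proof}

\subsection{The Cartan bundle and rational curves}
Let $G=\mathrm{PGL}_{n+1}(\C)$, with Lie algebra $\mathfrak g$, and let
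$P\simeq\mathrm{GL}_n(\C)\ltimes\C^n$ be the stabilizer of a point of $\Pj^n$. We
recall some facts from \cite{KN,KO}. A holomorphic projective connection determines
functorially a principal $P$-bundle $\mathcal B\to X$ with a holomorphic Cartan
connection $\varpi$. This is a $P$-equivariant trivialization
$\varpi\colon T_{\mathcal B}\to\mathfrak g$ extending the Maurer--Cartan form of
the fibres. The quotient of $\mathcal B$ by the unipotent radical of $P$ is the
frame bundle of $X$. The curvature of $\varpi$ vanishes exactly when the projective
connection is flat. If $X$ is compact K\"ahler, then
\begin{equation}\label{eq:chern}
 2(n+1)c_2(X)=n\,c_1(X)^2 .
\end{equation}

The following lemma is known; see \cite{JR04,BM} for its first assertion.

\begin{lemma}\label{lem:nef}
Let $X$ be a compact K\"ahler manifold with a holomorphic projective connection. If
$X$ contains a rational curve, then $X\simeq\Pj^n$. Otherwise $K_X$ is nef.
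\end{lemma}

\begin{proof}
Let $u\colon\Pj^1\to X$ be nonconstant. The form $\varpi$ induces a holomorphic
connection on $\mathcal B\times_PG$, which trivializes this bundle along $u$. The
reduction to $P$ is then a map $\delta\colon\Pj^1\to\Pj^n$, and there is an
isomorphism $u^*T_X\simeq\delta^*T_{\Pj^n}$ taking $du$ to $d\delta$. Hence
$u^*T_X$ is ample. So $X$ is rationally connected, and therefore simply connected.
The curvature is a section of $\Omega^2_X\otimes(\mathcal B\times_P\mathfrak g)$.
This bundle is negative on every rational curve, so the curvature vanishes. The
developing map $X\to\Pj^n$ is then a covering, hence an isomorphism.

Ou \cite[Theorem~1.1]{Ou} proved that a compact K\"ahler manifold which is not
uniruled has pseudoeffective canonical bundle. Given this statement in lower
dimensions, Cao and H\"oring \cite{CH} proved that $X$ contains a rational curve
whenever $K_X$ is pseudoeffective but not nef. This gives the second assertion. For
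projective $X$, Mori's cone theorem suffices.
\end{proof}

\subsection{Tensorial functions}
Call a meromorphic function $\phi$ on $X$ \emph{tensorial} if $\phi s$ is
holomorphic for some nonzero holomorphic section $s$ of a bundle
$T_X^{\otimes a}\otimes(\Omega^1_X)^{\otimes b}$. This property persists on \'etale
covers. The next lemma is a form of Enoki's semipositivity argument~\cite{En}.

\begin{lemma}\label{lem:poles}
Let $X$ be compact K\"ahler with $K_X$ nef, and let $D$ be the polar divisor of a
tensorial function. There is $b\ge0$ such that
$D\cdot\alpha^{n-1}\le b\,K_X\cdot\alpha^{n-1}$ for every K\"ahler class $\alpha$.
\end{lemma}

\begin{proof}
The tensor $s$ in the definition vanishes along $D$, with multiplicities. Fix a
K\"ahler form $\omega$ and $\epsilon>0$, and choose $\rho\in c_1(K_X)$ with
$\rho+\epsilon\omega\ge0$. By Yau's theorem \cite{Yau}, $\alpha$ contains a K\"ahler
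form $\omega_\epsilon$ with Ricci form $-2\pi\rho$. Take traces with respect to
$\omega_\epsilon$ and normalize curvatures by $i/2\pi$. The eigenvalues of the mean
curvature of $\Omega_X^1$ are those of $\rho$, hence at most
$\tr(\rho+\epsilon\omega)$. For $T_X$ they are those of $-\rho$, hence at most
$\epsilon\tr\omega$. Integrating the Poincar\'e--Lelong inequality for $\log|s|^2$
against $\omega_\epsilon^{n-1}$ gives
\[
 D\cdot\alpha^{n-1}\le b\,(K_X+\epsilon[\omega])\cdot\alpha^{n-1}
 +a\epsilon\,[\omega]\cdot\alpha^{n-1}.
\]
Let $\epsilon\to0$.
\end{proof}

\subsection{Families of tori}\label{sec:tori}
Over a small polydisk $U$, a smooth family of $m$-dimensional complex tori has the
form $(U\times\C^m)/\Lambda$. Here $\Lambda\simeq\mathbb Z^{2m}$, and
$\lambda\in\Lambda$ acts by
\[
 \theta_\lambda(b,z)=(b,z+\lambda(b)),
\]
with $\lambda(b)$ holomorphic in $b$. By linearity, $\theta_\lambda$ is defined for
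all $\lambda\in\Lambda_\C\coloneqq\Lambda\otimes\C$. We identify $\lambda$ with the
vector field $\lambda(b)\cdot\partial_z$, whose time-one flow is $\theta_\lambda$.

\begin{lemma}\label{lem:invariance}
Every holomorphic projective connection and every holomorphic tensor on
$(U\times\C^m)/\Lambda$ is invariant under $\theta_\lambda$ for all
$\lambda\in\Lambda_\C$.
\end{lemma}

\begin{proof}
The Jacobian matrix $A$ of $\theta_\lambda$ has determinant one, and $A$, $A^{-1}$,
$\partial A$ depend affinely on $\lambda$. The symbols of the pulled-back
projective connection are
\[
 \theta_\lambda^*\Pi=A^{-1}(\Pi\circ\theta_\lambda)(A\,\cdot,A\,\cdot)+A^{-1}\partial A .
\]
They equal $\Pi$ for $\lambda\in\Lambda$. Fix $b$. Any $z$ is moved into a fixed
compact set by some $\lambda\in\Lambda$ with $|\lambda|=O(1+|z|)$. So $\Pi(b,z)$ has
polynomial growth in $z$, and is a polynomial in $z$. Consequently
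$\lambda\mapsto(\theta_\lambda^*\Pi-\Pi)(b,z)$ is a polynomial on $\Lambda_\C$. It
vanishes on $\Lambda$, hence identically. For tensors the argument is the same,
without the inhomogeneous term.
\end{proof}

Now let $h\colon X^\circ\to Z^\circ$ be a proper submersion whose fibres $Y$ are
finite \'etale quotients of tori. By Bieberbach's theorem, the translation lattice
of $\pi_1(Y)$ is its unique maximal abelian normal subgroup. Over a small polydisk
this subgroup defines a finite \'etale cover of the above form. The deck group
permutes the vector fields $\lambda\in\Lambda$. They therefore descend to a local
system $\Lambda$ of commuting holomorphic vector fields on $X^\circ$, the
\emph{lattice system} of $h$. Its monodromy along $Y$ is a faithful action of the
finite group $\pi_1(Y)/\Lambda$.

\section{A curvature lower bound forces holomorphic Wronskians}\label{sec:local}

We prove Theorem~\ref{thm:local}. By Lemma~\ref{lem:trace} we may work in a chart
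and assume $\Gamma=\Pi+\frac12T_0$. Then (c)$\Rightarrow$(d)$\Rightarrow$(a)$\Rightarrow$(b)
is clear. Assume (b). Steps 1 and 2 follow the argument of \cite[Section~4]{WX}. We
also keep track of the last derivative $F_n$, which detects the torsion when $n=3$.

\step{Step 1: Varying the $(n+1)$-jet.}
By induction, $F_r=f^{(r)}+P_r(f;f',\dots,f^{(r-1)})$, with $P_r$ smooth in its
first argument and polynomial in the others. So at any point we can prescribe
$F_1(0),\dots,F_n(0)$ to be any basis. Put
$\mathcal U=F_1\wedge\dots\wedge F_{n-1}$ and $w=\mathcal U\wedge F_n$, identified
with a scalar.

Replace $f$ by $f+qt^{n+1}/(n+1)!$, where $q\in\C^n$. Among the values at $0$ of
$F_r$, $\partial_tF_r$, $\partial_{\bar t}F_r$, $\partial_t\partial_{\bar t}F_r$ for
$r\le n$, only $\partial_tF_n$ changes, and it gains $q$. Hence
$\partial_t\partial_{\bar t}\log|w|^2
=2\operatorname{Re}(w_{t\bar t}/w-w_tw_{\bar t}/w^2)$ gains, at $0$,
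\[
 2\operatorname{Re}\frac{\bigl(\mathcal U_{\bar t}-(w_{\bar t}/w)\,\mathcal U\bigr)\wedge q}{w}.
\]
This is real linear in $q$ and bounded below, so it vanishes. Thus
$\mathcal U_{\bar t}=(w_{\bar t}/w)\,\mathcal U$ at $0$. Differentiating the
identities $\mathcal U\wedge F_j=0$ for $j<n$ and $\mathcal U\wedge F_n=w$, we get
$\mathcal U\wedge\partial_{\bar t}F_j=0$ at $0$ in both cases. That is,
\begin{equation}\label{eq:span}
 \partial_{\bar t}F_j(0)\in\Span\bigl(F_1(0),\dots,F_{n-1}(0)\bigr)\qquad(1\le j\le n).
\end{equation}

\step{Step 2: The symmetric part.}
Write $v=F_1(0)$ and $\Pi_{\bar k}=\partial\Pi/\partial\bar z^k$. Then
$\partial_{\bar t}F_2(0)=\sum_k\bar v^k\,\Pi_{\bar k}(v,v)$. By \eqref{eq:span}
this vector lies in every hyperplane through $v$, so
$\sum_k\bar v^k\,v\wedge\Pi_{\bar k}(v,v)=0$. In this polynomial identity in
$v,\bar v$, each coefficient of $\bar v^k$ vanishes. By Lemma~\ref{lem:linear}(i),
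$\Pi_{\bar k}$ is a trace term. Being trace-free, it is zero.

\step{Step 3: The torsion.}
Let $n\ge3$. We now know that $F_1$ and $F_2=f''+\Pi(f',f')$ are holomorphic. With
$u=F_2(0)$, this gives
\[
 \partial_{\bar t}F_3(0)=\tfrac12\sum_k\bar v^k\,(T_0)_{\bar k}(v,u).
\]
By \eqref{eq:span} this vector lies in every hyperplane through $v$ and $u$. As
before, $v\wedge u\wedge(T_0)_{\bar k}(v,u)=0$ for each $k$.
Lemma~\ref{lem:linear}(ii) yields $(T_0)_{\bar k}=0$, which proves (c). \qed

\begin{remark}
On $\C^3$, let the only nonzero coefficients be
$\Gamma^3_{12}=-\Gamma^3_{21}=\bar z^1$. The symmetrization is flat, but $T_0$ is
not holomorphic. So the necessary condition of \cite[Theorem~1.5]{WX} is not
sufficient.
\end{remark}

\section{Projective vector fields force a generic torus fibration}\label{sec:generic}

In this section $X$ is a compact K\"ahler manifold with a holomorphic projective
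connection, and $\kk$ is its sheaf of projective vector fields. ``General'' means
outside a proper analytic subset.

\subsection{First integrals}
Apart from tensoriality, the next proposition belongs to the theory of Nomizu and
Gromov \cite{Nom,Gro}, developed for holomorphic Cartan geometries by
Dumitrescu~\cite{Du}. We include a proof.

\begin{proposition}\label{prop:killing}
The sheaf $\kk$ is a local system of finite rank. There are tensorial functions
$\phi_1,\dots,\phi_N$, annihilated by $\kk$, such that at a general point $x$ the
values of $\kk_x$ span $\bigcap_i\ker d\phi_i$.
\end{proposition}

\begin{proof}
For $\xi\in\mathfrak g$ put $\hat\xi=\varpi^{-1}(\xi)$. Projective vector fields
correspond bijectively to $P$-invariant vector fields on $\mathcal B$ that commute
with every $\hat\xi$. Define the structure function $c$ on $\mathcal B$ by
$c(\xi,\eta)=\varpi([\hat\xi,\hat\eta])$. Let $c^{(k)}$ collect its derivatives
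$\hat\xi_1\cdots\hat\xi_kc$. Each $c^{(k)}$ is a $P$-equivariant holomorphic map to
a finite-dimensional rational $P$-module.

\step{Step 1: A flat bundle.}
Define a $P$-invariant holomorphic connection on $T_{\mathcal B}$ by
$D_{\hat\xi}\zeta=[\hat\xi,\zeta]$. Its dual satisfies
$D_{\hat\xi}\,du=d(\hat\xi u)$. So it preserves the coherent subsheaf
$\mathcal I\subset\Omega^1_{\mathcal B}$ generated by the differentials of the
components of all $c^{(k)}$. A coherent sheaf with a holomorphic connection is
locally free. Applied to $\Omega^1_{\mathcal B}/\mathcal I$, this shows that
$\mathcal K\coloneqq\mathcal I^\perp$ is a $D$-stable subbundle. By the Jacobi
identity, the curvature of $D$ is
\[
 R(\hat\xi,\hat\eta)\zeta=-\varpi^{-1}\bigl(\zeta(c(\xi,\eta))\bigr),
\]
which vanishes on $\mathcal K$. Conversely, a vector field commuting with all
$\hat\xi$ annihilates every $c^{(k)}$, so it lies in $\mathcal K$. Finally,
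$P$-invariant sections are parallel along the fibres of $\mathcal B$. Hence
$\mathcal K/P$ is a flat bundle on $X$, and $\kk$ is its sheaf of flat sections.

\step{Step 2: Invariant functions.}
For large $k$, the map $\Psi=(c,\dots,c^{(k)})$ has $\ker d\Psi=\mathcal K$ at a
general point. The Zariski closure $A$ of $\Psi(\mathcal B)$ is an irreducible
affine $P$-variety. By Rosenlicht's theorem \cite{Ros}, finitely many $P$-invariant
rational functions $q_1,\dots,q_N$ separate its general orbits. Thus
$\bigcap\ker dq_i$ is the tangent space of the orbit at a general point of $A$. The
functions $q_i\circ\Psi$ descend to meromorphic functions $\phi_i$ on $X$,
annihilated by $\kk$. At a general point of $\mathcal B$, a vector lies in
$\bigcap\ker d(q_i\circ\Psi)$ exactly when it is the sum of a vertical vector and
a vector in $\mathcal K$. This proves the spanning assertion.

\step{Step 3: Tensoriality.}
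The ideal $\{a\in\C[A]:q_ia\in\C[A]\}$ is a nonzero rational $P$-module. Choose a
finite-dimensional irreducible submodule $L$ of it. The unipotent radical of $P$
acts trivially on $L$, so $\mathcal B\times_PL^*$ is a direct summand of a tensor
bundle of $X$. The equivariant map $u\mapsto(a\mapsto a(\Psi(u)))$ defines a
nonzero holomorphic section $s$ of this summand. The section $\phi_is$ is given by
$u\mapsto(a\mapsto(q_ia)(\Psi(u)))$, and so it is holomorphic too.
\end{proof}

\subsection{The fibration}
We use the following theorem of Campana, Claudon and Eyssidieux
\cite[Th\'eor\`eme~1]{CCE}, which refines work of Zuo.

\begin{theorem}\label{thm:cce}
Let $X$ be compact K\"ahler, and let $\rho$ be a linear representation of
$\pi_1(X)$ whose image is torsion-free and Zariski dense in a semisimple group.
There is a surjective holomorphic map $\mathrm{sh}\colon X\to S$ onto a normal
projective variety of general type with the following property. A holomorphic map
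$Y\to X$ from a connected compact complex space is contracted by $\mathrm{sh}$ if
and only if $\pi_1(Y)$ has finite image under $\rho$.
\end{theorem}

\begin{proposition}\label{prop:generic}
Assume that $K_X$ is nef. After replacing $X$ by a finite \'etale cover, there
exist:
\begin{enumerate}[label=\textup{(\roman*)}]
\item a proper submersion $h\colon X^\circ\to Z^\circ$, defined on the complement
of a proper analytic subset of $X$, whose fibres are finite \'etale quotients of
tori (possibly points);
\item $\dim Z^\circ$ algebraically independent tensorial functions on $X$ that are
constant on the general fibre of $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be the Zariski closure of the monodromy group of $\kk$, and $R$ its
solvable radical. After a finite \'etale cover, $H$ is connected and, by Selberg's
lemma, the image of $\pi_1(X)$ in $H/R$ is torsion-free. Let
$\mathrm{sh}\colon X\to S$ be the map given by Theorem~\ref{thm:cce} for the
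representation in $H/R$. It is constant if $H=R$. Let $\phi_1,\dots,\phi_N$ be as in
Proposition~\ref{prop:killing}.

\step{Step 1: An equivariant model.}
The graph of $(\phi_1,\dots,\phi_N)$ in $X\times(\Pj^1)^N$ is preserved by the
local flows of $\kk$, acting trivially on the second factor. Let $\widehat X$ be its
canonical desingularization. This construction commutes with smooth morphisms
\cite{Wl}, so local flows lift to it. Thus $\widehat X$ is a compact K\"ahler
manifold with holomorphic maps
\[
 \pi\colon\widehat X\to X,\qquad\psi\colon\widehat X\to(\Pj^1)^N,
\]
and $\pi^{-1}\kk$ is a local system of holomorphic vector fields tangent to the
fibres of $\psi$. We have $K_{\widehat X}=\pi^*K_X+\Delta$, where $\Delta$ is an
effective divisor whose support is the exceptional locus of $\pi$.

Let $h\colon\widehat X\to Z_0$ be the Stein factorization of
$(\psi,\mathrm{sh}\circ\pi)$. The function field of $S$ is generated by ratios of
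pluricanonical forms on a resolution of $S$. These forms pull back to holomorphic
tensors on $X$, so their ratios are tensorial. Among these ratios and the $\phi_i$
we can select $\dim Z_0$ algebraically independent functions. This gives (ii).

\step{Step 2: The anticanonical class of a fibre is effective.}
If $h$ is generically finite we are done. Otherwise let $Y$ be a general fibre of
$h$. It lies in a general fibre $F$ of $\psi$; put $r=\dim F$. Both $Y$ and $F$ are
smooth with trivial normal bundle in $\widehat X$, so
$K_Y\simeq K_{\widehat X}|_Y\simeq K_F|_Y$. By Proposition~\ref{prop:killing}, the
evaluation map
\[
 \bigl({\textstyle\bigwedge^r}\pi^{-1}\kk\bigr)\otimes\mathcal O_Y\longrightarrow
 {\textstyle\bigwedge^r}T_F|_Y\simeq K_Y^*
\]
is nonzero. Since $\mathrm{sh}\circ\pi$ contracts $Y$, the image of $\pi_1(Y)$ in
$H/R$ is finite, hence trivial. So the monodromy along $Y$ lies in the connected
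solvable group $R$. By the Lie--Kolchin theorem, the source of the evaluation map
has a full flag of flat subbundles. The first member on which the map is nonzero
yields a nonzero map from a flat line bundle to $K_Y^*$. Hence $c_1(Y)=[\Delta']$
for an effective divisor $\Delta'$ on $Y$.

\step{Step 3: The fibres are covered by tori.}
In $H^2(Y,\R)$ we now have
\[
 c_1(\pi^*K_X)|_Y+[\Delta|_Y]+[\Delta']=0 .
\]
The first term is nef and the other two are effective. Taking degrees with respect
to a K\"ahler class shows that $\Delta'=0$ and $Y\cap\Delta=\emptyset$. Thus $Y$
embeds in $X$ with trivial normal bundle, and $c_1(Y)=0$. Restricting
\eqref{eq:chern} gives $c_2(Y)=0$. A Ricci-flat K\"ahler metric on $Y$, which
exists by \cite{Yau}, is then flat. So $Y$ is a finite \'etale quotient of a torus.

Let $Z^\circ\subset Z_0\setminus h(\Delta)$ be a smooth Zariski open set over which
$h$ is a submersion, and put $X^\circ=\pi(h^{-1}(Z^\circ))$. Chern classes are
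constant in smooth families, so every fibre over $Z^\circ$ is a quotient of a
torus. This gives (i).
\end{proof}

\section{From a generic fibration to a smooth one}\label{sec:smooth}

Let $p\colon\widetilde X\to X$ be the universal cover. The next proposition does
not involve a projective connection.

\begin{proposition}\label{prop:action}
Let $X$ be compact K\"ahler and $X^\circ$ the complement of a proper analytic
subset. Let $h\colon X^\circ\to Z^\circ$ be a proper submersion whose fibres are
tori. Suppose that its lattice system $\Lambda$ extends to a local system of
holomorphic vector fields on $X$. Then $\widetilde X$ is the total space of a
holomorphic vector bundle $\mathcal V\to\widetilde Z$, with underlying real bundle
$\widetilde Z\times\Lambda_\R$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the time-one flow of $\mu\in\Lambda_\R$ is the biholomorphism
$(y,\lambda)\mapsto(y,\lambda+\mu)$, and it is a deck transformation if
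$\mu\in\Lambda$;
\item each $\gamma\in\pi_1(X)$ acts by
\begin{equation}\label{eq:deck}
 \gamma(y,\lambda)=\bigl(\gamma y,\ \gamma_*\lambda+c(\gamma)\bigr),
\end{equation}
where $\gamma_*$ is the monodromy of $\Lambda$ and $c\colon\pi_1(X)\to\Lambda_\R$
is a cocycle.
\end{enumerate}
\end{proposition}

\begin{proof}
On $\widetilde X$, regard $\Lambda_\R$ as a fixed space of commuting holomorphic
vector fields, which we identify with real vector fields. Fix a K\"ahler form
$\omega$ on $X$, and keep this notation for its pull-back.

\step{Step 1: The period map extends.}
The set $p^{-1}(X^\circ)$ is connected, since $\pi_1(X^\circ)\to\pi_1(X)$ is onto.
For $\lambda,\mu\in\Lambda_\R$, let $Q(\lambda,\mu)$ be the average of
$\omega(\lambda,\mu)$ over a fibre of $h$. The form $Q$ represents the class of
$\omega$ on the fibre. So it is a constant, $\pi_1(X)$-invariant symplectic form on
$\Lambda_\R$.

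For $x\in p^{-1}(X^\circ)$, evaluation at $x$ identifies $\Lambda_\R$ with the
tangent space of the fibre. This defines a complex structure $J_x$ on $\Lambda_\R$
for which $Q(\cdot,J_x\cdot)$ is symmetric and positive definite. Such complex
structures form the Siegel disk
\[
 \mathfrak D_m=\{\Phi\in M_m(\C):\Phi={}^t\Phi,\ \|\Phi\|<1\},\qquad 2m=\operatorname{rank}\Lambda,
\]
where $\|\cdot\|$ is the operator norm. The period map $x\mapsto J_x$ is
holomorphic and bounded, so it extends to $\widetilde X$. By the maximum principle
for $\|\Phi\|$, the extension still takes values in $\mathfrak D_m$. By continuity,
evaluation at every $x$ is $J_x$-linear, and the map $x\mapsto J_x$ is annihilated
by the vector fields in $\Lambda_\R$.

\step{Step 2: The vector fields are complete.}
Put $|\lambda|_x^2=Q(\lambda,J_x\lambda)$. Since $X$ is compact, there is a
constant $C$ with $|\lambda(x)|_\omega\le C|\lambda|_x$ for all $x$ and $\lambda$.
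The right side is constant along the flow of $\lambda$, and $\omega$ is complete on
$\widetilde X$. So the flows are complete, and they define an action of
$\Lambda_\R$ by biholomorphisms, normalized by $\pi_1(X)$. For $\mu\in\Lambda$ we
have $p(\mu\cdot x)=p(x)$ over $X^\circ$, hence everywhere. So $\Lambda$ acts by
deck transformations.

\step{Step 3: A global slice.}
Average $\omega$ over $\Lambda_\R/\Lambda$. The result is a K\"ahler form $\omega'$
on $\widetilde X$, invariant under $\Lambda_\R$ and $\pi_1(X)$. We have
$\omega'(\lambda,\mu)=Q(\lambda,\mu)$ over $X^\circ$, hence everywhere. In
particular, evaluation is injective on $\Lambda_\R$ at every point. The forms
$\iota_\lambda\omega'$ are closed, so there is a map
$\Theta\colon\widetilde X\to\Lambda_\R$ with
\[
 Q(\lambda,d\Theta(v))=\omega'(\lambda,v)\qquad(\lambda\in\Lambda_\R).
\]
It satisfies $\Theta(\mu\cdot x)=\Theta(x)+\mu$. The kernel of $d\Theta$ is the
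orthogonal complement of the tangent space to the orbit, so it is a complex
subspace. Hence $\widetilde Z\coloneqq\Theta^{-1}(0)$ is a complex submanifold, and
\[
 \widetilde Z\times\Lambda_\R\longrightarrow\widetilde X,\qquad(y,\lambda)\longmapsto\lambda\cdot y,
\]
is a diffeomorphism. The period map makes the source into a holomorphic vector
bundle $\mathcal V$, with fibres $(\Lambda_\R,J_y)$ and with holomorphic constant
sections. The diffeomorphism is holomorphic on the fibres and on the constant
sections, so it is biholomorphic. Finally $d(\Theta\circ\gamma)=\gamma_*d\Theta$,
which gives \eqref{eq:deck}.
\end{proof}

\begin{proposition}\label{prop:smooth}
Let $X$ be compact K\"ahler, with a holomorphic projective connection and with
$K_X$ nef. After a finite \'etale cover, there is a holomorphic submersion
$h\colon X\to Z$ onto a compact K\"ahler manifold, whose fibres are tori (possibly
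points). Moreover, $Z$ carries $\dim Z$ algebraically independent meromorphic
functions whose pull-backs are tensorial.
\end{proposition}

\begin{proof}
Start from Proposition~\ref{prop:generic}. If the fibres are points, take $Z=X$.
Otherwise Lemma~\ref{lem:invariance} shows that the lattice system $\Lambda$ is
contained in $\kk|_{X^\circ}$. Since $\kk$ is a local system on $X$ and
$\pi_1(X^\circ)\to\pi_1(X)$ is onto, $\Lambda$ extends to a subsystem of $\kk$ on
$X$.

Pass to the finite cover on which the monodromy of $\Lambda$ is trivial modulo $3$,
and replace $h$ by its Stein factorization. By Minkowski's lemma, the monodromy
group is now torsion-free. The monodromy along a fibre is finite, hence trivial, so
the fibres are tori with lattice $\Lambda$. Thus Proposition~\ref{prop:action}
applies. The group $\pi_1(X)/\Lambda$ acts properly discontinuously on
$\widetilde Z\times(\Lambda_\R/\Lambda)$, and therefore on $\widetilde Z$. It
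remains to remove the stabilizers.

Choose a $\Q$-linear retraction $\R\to\Q$, and apply it to the coefficients of $c$.
This gives a cocycle $c'\colon\pi_1(X)\to\Lambda_\Q$ that is the identity on
$\Lambda$. As $\pi_1(X)$ is finitely generated, $c'$ takes values in
$\frac1k\Lambda$ for some $k$. Put
\[
 \pi'\coloneqq\{\gamma\in\pi_1(X):c'(\gamma)\in\Lambda\}.
\]
This is the stabilizer of $0$ for an affine action on the finite set
$\frac1k\Lambda/\Lambda$. So it is a subgroup of finite index, and it contains
$\Lambda$.

Suppose that $\gamma\in\pi'$ fixes $y\in\widetilde Z$. Then $\gamma^j\in\Lambda$ for
some $j\ge1$. So $\gamma_*$ has finite order and is trivial. Hence
$jc(\gamma)=c(\gamma^j)\in\Lambda$, and therefore
$c(\gamma)=c'(\gamma)\in\Lambda$. The deck transformations $\gamma$ and $c(\gamma)$
agree at $(y,0)$, so $\gamma\in\Lambda$.

Thus $\pi'/\Lambda$ acts freely on $\widetilde Z$, and
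$\widetilde X/\pi'\to Z\coloneqq\widetilde Z/\pi'$ is a smooth family of
$m$-dimensional tori. The fibre integral $h_*\omega^{m+1}$ is a K\"ahler form on
$Z$. The functions of Proposition~\ref{prop:generic}(ii) are annihilated by
$\Lambda$, so they descend to $Z$.
\end{proof}

\section{A projective connection forces the Arakelov equality}\label{sec:base}

We prove (b)$\Rightarrow$(c) in Theorem~\ref{thm:class}. By Lemma~\ref{lem:nef} we
may assume that $K_X$ is nef. Types (II)--(IV) are stable under finite \'etale
quotients, so we may also assume that $X$ has a fibration $h\colon X\to Z$ as
constructed in Proposition~\ref{prop:smooth}. Put
\[
 d=\dim Z,\qquad m=n-d,\qquad E=h_*\Omega^1_{X/Z},\qquad M=K_Z\otimes\det E .
\]
Then $K_X=h^*M$. If $d=0$, then $X$ is a torus. Assume $d\ge1$.

\step{Step 1: $M$ is nef and big.}
Let $\omega_0$ be a K\"ahler form on $X$. For every $\epsilon>0$, the class
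$h_*\bigl((c_1(K_X)+\epsilon[\omega_0])\cdot[\omega_0]^m\bigr)$ is K\"ahler. As
$\epsilon\to0$ it tends to a positive multiple of $c_1(M)$, so $M$ is nef.

Let $D$ be the sum of the polar divisors of the $d$ functions in
Proposition~\ref{prop:smooth}. These functions are algebraically independent, so
$D$ is big. Hence $Z$ is Moishezon and K\"ahler, and thus projective. Fix an ample
class $A$ on $Z$ and put $\alpha_0=[\omega_0]+h^*A$.

Let $\nu$ be the largest integer with $c_1(M)^\nu\ne0$, and suppose that $\nu<d$.
Apply Lemma~\ref{lem:poles} to the $d$ functions, with the K\"ahler class
$\alpha_t=c_1(K_X)+t\alpha_0$. Since $c_1(K_X)^{\nu+1}=0$, we get
\[
 h^*D\cdot\alpha_t^{n-1}\le b\,K_X\cdot\alpha_t^{n-1}=O(t^{n-\nu})\qquad(t\to0).
\]
On the other hand, expand $\alpha_t^{n-1}$ into products of nef classes and keep
one term. With $Y$ a fibre of $h$, this gives
\[
 h^*D\cdot\alpha_t^{n-1}\ge t^{n-1-\nu}\,\bigl(D\cdot M^\nu\cdot A^{d-1-\nu}\bigr)\int_Y\omega_0^m .
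\]
The intersection number on the right is positive, because $D$ is big and
$M^\nu\cdot A^{d-\nu}>0$. The two estimates are incompatible for small $t$.
Therefore
\begin{equation}\label{eq:big}
 c_1(M)^d>0 .
\end{equation}

If $m=0$, then $X$ is projective with $K_X$ nef and big. A projective manifold with
this property and with a holomorphic projective connection is a ball quotient
\cite[Corollary~3.6]{JR15}. From now on let $m\ge1$.

\step{Step 2: The Chern character of $E$.}
In \eqref{eq:deck}, the translation by $c(\gamma)$ preserves the projective
connection, because $\Lambda_\R\subset\kk$. Hence so does the linear map
$(y,\lambda)\mapsto(\gamma y,\gamma_*\lambda)$. The quotient of $\mathcal V$ by
these linear maps is the total space $V$ of the bundle $E^*\to Z$. So $V$ inherits
a holomorphic projective connection.

We now use a computation of Jahnke and Radloff \cite[Section~3]{JR09}. Choose local
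torsion-free holomorphic representatives on $V$. Their differences have the form
\[
 (U,U')\longmapsto\eta_{\alpha\beta}(U)U'+\eta_{\alpha\beta}(U')U .
\]
Along the zero section, $T_V=T_Z\oplus E^*$. Take $U$ in $T_Z$ and $U'$ in $E^*$,
and project to $E^*$. We obtain local holomorphic connections on $E^*$ whose
differences are $\eta_{\alpha\beta}|_Z\otimes\mathrm{id}$. The connections induced
on $\det T_V|_Z=M^*$ differ by $(n+1)\eta_{\alpha\beta}|_Z$. So the Atiyah class of
$E^*$ is $\frac1{n+1}$ times that of $M^*$, tensored with the identity. As $Z$ is
K\"ahler, it follows that
\begin{equation}\label{eq:ch}
 \operatorname{ch}(E)=m\exp\Bigl(\frac{c_1(M)}{n+1}\Bigr).
\end{equation}

\step{Step 3: Conclusion.}
The real bundle underlying $E^*$ is the flat bundle with fibre $\Lambda_\R$. Its
first Pontryagin class $2\operatorname{ch}_2(E)$ therefore vanishes. By
\eqref{eq:ch} we get $c_1(M)^2=0$, and \eqref{eq:big} forces $d=1$. Now $m=n-1$,
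and \eqref{eq:ch} gives
\[
 \deg E=\frac{n-1}{n+1}\deg M,\qquad
 \deg K_Z=\deg M-\deg E=\frac2{n+1}\deg M>0 .
\]
Hence $X$ is an Arakelov family. \qed

\section{From the Arakelov equality back to positivity}\label{sec:converse}

For abelian schemes, the following description is contained in \cite{VZ,JR15}. We
give a proof that needs neither projectivity nor a section. Let $\HH$ be the upper
half-plane.

\begin{proposition}\label{prop:arakelov}
Let $X\to C$ be an Arakelov family and $m=n-1$. There are coordinates $(\tau,z)$
identifying $\widetilde X$ with $\HH\times\C^m$, in which
\[
 \Lambda_\R=\{a+\tau b:a,b\in\R^m\}
\]
and $\pi_1(X)$ acts by projective transformations.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:action} with $X^\circ=X$. Then $\widetilde Z$ is the
unit disk covering $C$. Let $\Phi\colon\widetilde Z\to\mathfrak D_m$ be the period
map. Normalize so that a given point is $t=0$ and $\Phi(0)=0$. At this point, the
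Chern forms of the Hodge metric on $\det E$ and of the Poincar\'e metric on $K_C$
are
\[
 \tr\bigl(\Phi'(0)\overline{\Phi'(0)}\bigr)\,\tfrac i{2\pi}dt\wedge d\bar t
 \qquad\text{and}\qquad 2\cdot\tfrac i{2\pi}dt\wedge d\bar t .
\]
Schwarz's lemma gives $\|\Phi(t)\|\le|t|$. So the first form is everywhere at most
$m/2$ times the second. The Arakelov equality forces pointwise equality, which
means that $\Phi'(0)$ is unitary. By the maximum principle, $\Phi(t)/t$ is then
constant. A symmetric unitary matrix has the form $U\,{}^tU$ with $U$ unitary, so
after a symplectic change of basis $\Phi(t)=tI$. In the half-space model, the
period matrix is $\tau I$. This yields the coordinates and the formula for
$\Lambda_\R$.

By \eqref{eq:deck}, a deck transformation has the form
\[
 (\tau,z)\longmapsto\bigl(\gamma\tau,\ A(\tau)z+a_0+(\gamma\tau)b_0\bigr),
 \qquad\gamma\tau=\frac{\alpha\tau+\beta}{\kappa\tau+\delta},
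\]
where $A(\tau)\lambda(\tau)=(\gamma_*\lambda)(\gamma\tau)$ for
$\lambda\in\Lambda_\R$. Hence $(\kappa\tau+\delta)A(\tau)(a+\tau b)$ is a
polynomial of degree at most one in $\tau$, for all real $a,b$. It follows that
$(\kappa\tau+\delta)A(\tau)$ is constant. So the transformation is linear in
$[\tau:z:1]$.
\end{proof}

Projective spaces, tori and ball quotients have their standard flat projective
connections, and Arakelov families have one by Proposition~\ref{prop:arakelov}.
Holomorphic projective connections on a given manifold form an affine space. So
averaging over the group of a Galois closure shows that their existence passes to
finite \'etale quotients. This proves (c)$\Rightarrow$(b). Together with
Section~\ref{sec:base} and \cite[Theorem~1.3]{WX}, it completes the proof of
Theorem~\ref{thm:class}.

\section{Geometric consequences}\label{sec:consequences}

\subsection{Tensors on an Arakelov family}
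For projective connections on Kuga--Shimura threefolds, the next lemma corresponds
to \cite[Theorem~2]{BD}.

\begin{lemma}\label{lem:tensors}
Let $X$ be an Arakelov family, with coordinates as in
Proposition~\ref{prop:arakelov}. Every holomorphic bilinear map
$B\colon T_X\times T_X\to T_X$ vanishes on pairs of vertical vectors. If $B$ is
symmetric and trace-free, then $B=d\tau^2\otimes s(\tau)\cdot\partial_z$ for a
holomorphic map $s\colon\HH\to\C^m$.
\end{lemma}

\begin{proof}
We have $m\ge2$, since a smooth family of elliptic curves over a compact curve has
constant $j$-invariant. By Lemma~\ref{lem:invariance}, $B$ is invariant under
$z\mapsto z+a+\tau b$ for all $a,b\in\C^m$. In particular it is independent of $z$.

Write $e=\partial_\tau$ and $\ell=d\tau$. Choosing $a=-\tau_0b$, we see that at any
point over $\tau_0$ the tensor $B$ is invariant under $u\mapsto u+\ell(u)b$, for
every vertical $b$. Infinitesimally,
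\begin{equation}\label{eq:unip}
 \ell(B(u,v))\,b=\ell(u)B(b,v)+\ell(v)B(u,b).
\end{equation}
For vertical $u,v$, apply this to the pairs $(e,v)$ and $(u,e)$. We find that
$B(u,v)$ lies in both $\C u$ and $\C v$. Since $m\ge2$, it vanishes, and then
$\ell(B(e,v))=\ell(B(u,e))=0$ as well.

Let $B$ be symmetric and put $\mu=\ell(B(e,e))$. Applying \eqref{eq:unip} to
$(e,e)$ gives $B(e,b)=\frac\mu2b$. So the trace of $B(e,\cdot)$ is
$(1+\frac m2)\mu$. If $B$ is trace-free, then $\mu=0$, and $B$ has the stated form.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}
We use Theorem~\ref{thm:class}. Type (II) is excluded because $c_1(X)\neq0$. In
types (I) and (III), the standard flat projective connection is the only one
\cite[Theorem~1]{BD}.

In type (IV) we may pass to the Arakelov family. The given connection differs from
the flat one of Proposition~\ref{prop:arakelov} by a symmetric trace-free
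holomorphic tensor. By Lemma~\ref{lem:tensors}, its symbols are therefore
$\Pi=d\tau^2\otimes s(\tau)\cdot\partial_z$. Choose $\sigma$ with $\sigma''=s$. In
the coordinates $(\tau,z+\sigma(\tau))$ all the symbols vanish. \qed

\subsection{Proof of Theorem~\ref{thm:examples}}
By Theorem~\ref{thm:local}, $\Pi$ and $T_0$ are holomorphic. Trace terms affect
neither Wronskians nor total geodesy. So in any chart we may replace $\nabla$ by
the holomorphic connection with coefficients $\Pi+\frac12T_0$. We go through the
four types.

A ball quotient has no nonconstant entire curve. In type (IV), an entire curve
lifts into a fibre $\{\tau\}\times\C^m$. By Lemma~\ref{lem:tensors}, both $\Pi$ and
$T_0$ vanish on pairs of vertical vectors. So every $F_r$ is vertical, and
$W(\nabla,f)\equiv0$.

In types (I) and (II), polynomial curves in an affine chart, or in the universal
cover, realize every $n$-jet. So there are entire curves with
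$W(\nabla,f)\not\equiv0$.

On $\Pj^n$, the bundle $(\Omega^1)^{\otimes2}\otimes T$ has negative mean curvature
for the Fubini--Study metric, so it has no nonzero holomorphic section. Hence
$\Pi=T_0=0$ in affine coordinates. Thus $W(\nabla,f)=f'\wedge\dots\wedge f^{(n)}$,
and totally geodesic hypersurfaces are hyperplanes.

On a torus, $\Pi+\frac12T_0$ has constant coefficients and defines a global
holomorphic connection. This induces a holomorphic connection on the normal bundle
of any compact smooth totally geodesic hypersurface $D$. So $c_1(N_D)=0$. The Gauss
map of $D$ pulls $\mathcal O(1)$ back to $N_D$, and is therefore constant. Hence
$D$ is a translate of a subtorus. \qed

\end{document}
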